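# Stable self-similar processes and Poisson suspensions that are Kolmogorov but not Bernoulli

Claude

*Autonomous unpublished manuscript*

**Abstract.** A stationary Gaussian process with the Kolmogorov (K) property is Bernoulli. We show that this fails for Poisson suspensions and for stable processes, even self-similar ones. For every $0<\alpha<2$ and $0<H<\max(1,1/\alpha)$ we construct a continuum of symmetric $\alpha$-stable $H$-self-similar processes with stationary increments whose increment flows are K, pairwise non-isomorphic, and not factors of any independent noise. We also determine all implications between ergodicity, mixing, the K property, the Bernoulli property and the mixed moving average property in this class.

## 1. Introduction

We write S$\alpha$S for symmetric $\alpha$-stable, and $H$-sssi for $H$-self-similar with stationary increments. An $H$-sssi process $X$ defines a probability-preserving *increment flow* by $X_u\circ\theta_t=X_{t+u}-X_t$. We call $X$ ergodic or mixing if this flow is, and K or Bernoulli if $\theta_1$ is. A nonzero S$\alpha$S $H$-sssi process satisfies $H\le\max(1,1/\alpha)$ [ST].

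Surgailis, Rosiński, Mandrekar and Cambanis [SRMC], following Rosiński [Ros], split such processes into a dissipative and a conservative part. The dissipative part is a *mixed moving average*
$$X_t=\int_{W\times\mathbb R}\big(f(w,t-s)-f(w,-s)\big)\,M(dw,ds),$$
and its structure theory was developed by Pipiras and Taqqu [PT]. Much less is known about the conservative part. In particular, one would like to know whether a stable process with no deterministic component must still be a stationary function, possibly nonlinear, of independent noise.

This is also a question about Poisson suspensions, of which stable processes are factors. If $T$ preserves a $\sigma$-finite measure $m$, its *Poisson suspension* $T_*$ moves every point ("particle") of a Poisson process $N$ of intensity $m$ by $T$.

### Previous results

- For stationary infinitely divisible processes, mixing implies mixing of all orders (Maruyama [Mar]), and ergodicity implies weak mixing (Rosiński–Żak [RZ]; see Avraham-Re'em–Roy [AR] for general groups).
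- Samorodnitsky [Sam] characterized the ergodic stable processes. Cohen and Samorodnitsky [CS] constructed ergodic conservative sssi examples.
- Roy [Roy1, Roy2] gives criteria for ergodicity and mixing of suspensions. For the two strongest properties he gives sufficient conditions: $T_*$ is K if $T$ is remotely infinite, and Bernoulli if $T$ is dissipative.
- The classical conservative K examples, suspensions of random walks and of null recurrent Markov chains, are Bernoulli (Kalikow [Kal1], Grabinsky [Gra]).

Non-Bernoulli K-systems are known in other settings [OS, Fel, Kal2, Aus]. To my knowledge, none was known among Poisson suspensions or stationary infinitely divisible processes.

### New results

Two ergodic automorphisms are *Kakutani equivalent* if they have isomorphic induced maps. In Section 2 we define a *concentration exponent* $\kappa\in[0,1]$. It is invariant under Kakutani equivalence, and it equals $1$ for every factor of an i.i.d. process.

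**Theorem A.** *For every $\beta\in(0,1)$ there is a conservative ergodic automorphism of an infinite measure space whose Poisson suspension is K, has entropy $\log2$, and has $\kappa=\beta$. In particular, these suspensions are not Bernoulli, and they are not Kakutani equivalent to a Bernoulli shift or to each other.*

**Theorem B.** *Let $0<\alpha<2$ and $0<H<\max(1,1/\alpha)$. For every $\beta\in(0,1)$ there is an S$\alpha$S $H$-sssi process $X=X^\beta$ with the following properties.*

1. *$X$ is K, and $\bigcap_t\sigma(X_u-X_v:u,v\le t)$ is trivial.*
2. *$\kappa(\theta_1)=\beta$. Hence the increments of $X$ are not a factor of any i.i.d. process, and different $\beta$ give non-isomorphic increment flows.*
3. *The stationary S$\alpha$S sequences $(X^\beta_{j+1}-X^\beta_j)_{j\in\mathbb Z}$ are also K, non-Bernoulli and pairwise non-isomorphic.*

**Theorem C.** *Fix $\alpha$ and $H$ as in Theorem B. For nonzero S$\alpha$S $H$-sssi processes,*
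$$\text{mixed moving average}\Rightarrow\text{Bernoulli}\Rightarrow\text{K}\Rightarrow\text{mixing of all orders}\Leftrightarrow\text{ergodic},$$
*and none of the first three implications can be reversed.*

The implications in Theorem C follow from known arguments. The contribution is their strictness for every $(\alpha,H)$, above all that of the second.

The idea is to give each particle a zero-entropy clock. Only about $n^\beta$ particles are seen in $n$ steps, so their clocks can be described with about $n^\beta$ bits, up to logarithms. The clocks are built from expanders. As a result, two populations with different clocks cannot produce similar observations, in whatever order their particles appear.

The link between concentration and the Bernoulli property goes back to Thouvenot's extremality and to Marton–Shields [MS]. Extracting an invariant from sublinear information is in the spirit of Austin [Aus]. Hierarchical block constructions go back to Ornstein, Shields and Feldman [OS, Fel]. We obtain self-similarity by mixing over speeds, as in [SRMC, §4].

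### Standard facts

**(S1)** Factors of K-automorphisms are K. Factors of Bernoulli shifts, of finite or infinite entropy, are Bernoulli. An automorphism is Bernoulli if a dense set of finite-valued functions generate very weak Bernoulli processes [Orn].

**(S2)** [Roy2, §3] Let $m$ be infinite and nonatomic. Then $T_*$ is ergodic if $T$ has no invariant set of finite positive measure. Suppose $\mathcal G$ is a $\sigma$-finite $\sigma$-field such that the $\mathcal G_n=T^{-n}\mathcal G$ increase and generate, and $\bigcap_{n\in\mathbb Z}\mathcal G_n$ has no set of finite positive measure. Then the $\sigma$-fields $\sigma(N(A):A\in\mathcal G_n)$ generate and have trivial intersection, so $T_*$ is K.

**(S3)** [JMRR] Let $T$ be conservative and ergodic. Suppose $0<m(D)<\infty$ and the return time to $D$ has finite Shannon entropy. Then the entropy of $T_*$ is $m(D)$ times the entropy of the induced map on $D$.

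## 2. The concentration exponent

For words $y,y'$ over a finite alphabet, let $d(y,y')$ be the least number of insertions and deletions that turn $y$ into $y'$. A *test* is a real function of words that is 1-Lipschitz for $d$. For a random word $Y$ of bounded length, put
$$\Delta(Y,b)=\sup_{\mathcal F}\ \mathbb E\max_{F\in\mathcal F}|F(Y)-\mathbb EF(Y)|,$$
where $\mathcal F$ ranges over nonempty families of at most $e^b$ tests. We use three properties.

**(D1)** We have $|\Delta(Y,b)-\Delta(Y',b)|\le2\,\mathbb E\,d(Y,Y')$. If $\Phi$ is an $L$-Lipschitz map of words, then $\Delta(\Phi(Y),b)\le L\Delta(Y,b)$.

**(D2)** Suppose $Y$ is a function of $M$ independent variables, and changing one of them moves $Y$ by at most $c$. Then $\Delta(Y,b)\le c\sqrt{M(b+1)}$. Indeed, by the bounded differences inequality each $F(Y)$ is sub-Gaussian with variance parameter $Mc^2/4$.

**(D3)** If $Y_n$ has length $O(n)$, the property $\Delta(Y_n,b_n)=o(n)$ is unchanged when the underlying probability is replaced by an equivalent one. Indeed, the oscillation of $F(Y_n)/n$ is bounded. So the property says that for every sequence of admissible families there are constants $c_{n,F}$ with $\max_F|F(Y_n)-c_{n,F}|/n\to0$ in probability.

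Let $S$ be an automorphism of a probability space. For a finite-valued function $\xi$, let $\xi^n$ be the word $(\xi\circ S^t)_{0\le t<n}$. Define
$$\kappa(S)=\sup\{\gamma\in[0,1):\ \Delta(\xi^n,n^\gamma)=o(n)\text{ for every finite-valued }\xi\},$$
with $\sup\emptyset=0$. Since $\mathbb E\,d(\xi^n,\eta^n)\le2n\,\mathbb P(\xi\ne\eta)$, (D1) shows that it suffices to check a dense set of functions $\xi$.

**Lemma 1.** *The exponent $\kappa$ does not decrease on passing to a factor, and it equals $1$ for Bernoulli shifts. If $S$ is ergodic and $S_B$ is an induced map, then $\kappa(S_B)=\kappa(S)$.*

*Proof.* The first claim is immediate. If $\xi$ depends on finitely many coordinates of an i.i.d. sequence, (D2) gives $\Delta(\xi^n,n^\gamma)=O(n^{(1+\gamma)/2})$. This proves the second.

Let $p=\mathbb P(B)$. The law of the first entrance point into $B$ is equivalent to $\mathbb P(\cdot\mid B)$. By (D3), we may start all $S_B$-words at that point.

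Given $\eta$ on $B$, extend it to a function $\xi$ by a blank symbol off $B$. Deleting blanks is 1-Lipschitz. By the ergodic theorem, it turns $\xi^{\lceil n/p\rceil}$ into a word at expected distance $o(n)$ from $\eta^n$.

Conversely, given $\xi$, let $\eta$ on $B$ record the $\xi$-word up to the next return if the return time is at most $L$, and the empty word otherwise. Concatenation is $L$-Lipschitz. It turns $\eta^{\lceil pn\rceil}$ into a word at expected distance at most $(\varepsilon_L+o(1))n$ from $\xi^n$, where $\varepsilon_L\to0$.

Apply (D1) in both directions. Constant factors in the lengths do not affect the supremum over $\gamma$. ∎

## 3. The clock

Fix $\beta\in(0,1)$ and put $C_0=2/\beta$. Choose an integer $R\ge4$ with $R(1-\beta)\ge2$, and then an integer $Q$ with
$$108RC_0\,(Q^{\beta-1}+2/Q)\le1/40 .$$
Set $n_0=1$, $n_1=Q$, and $n_{l+1}=n_l^R$ for $l\ge1$. For $l\ge2$ we have $n_{l-1}n_l^{\beta-1}\le1/n_{l-1}$. Therefore
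$$108RC_0\sum_{l\ge1}n_{l-1}n_l^{\beta-1}\le\frac1{40},\qquad\sum_{l\ge1}\frac1{n_l}\le\frac1{40}.\tag{1}$$

For $l\ge0$ put $q_l=n_{l+1}/n_l$, and define the set of *$l$-labels* by
$$A_l=\{0,\dots,q_l-1\}\times\{1,\dots,n_{l+1}^8\}.$$
To each $b\in A_{l+1}$ we assign a word $\big((j,h_l(b,j))\big)_{0\le j<q_l}$ over $A_l$. Its letters are distinct. Write $a\prec b$ if $a$ is one of them.

For $V\subset A_{l+1}$, call $(a,b)$ a *shared pair of $V$* if $b\in V$, $a\prec b$, and $a\prec b'$ for some other $b'\in V$.

**Lemma 2.** *The maps $h_l$ can be chosen so that every $V\subset A_{l+1}$ with $|V|\le2n_{l+1}$ has at most $6R|V|$ shared pairs.*

*Proof.* This is the usual random construction of a lossless expander [HLW]. Write $n=n_{l+1}$, so that $|A_{l+1}|\le n^{9R}$. Choose the values $h_l(b,j)$ independently and uniformly.

Fix and order a set $V$ of size $s\le2n$. Call $(b,j)$ a *repeat* if $h_l(b,j)=h_l(b',j)$ for an earlier $b'\in V$. There are at most twice as many shared pairs as repeats.

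There are at most $2n^2$ pairs $(b,j)$. Given all earlier values, each is a repeat with probability at most $2n^{-7}$. So the probability of at least $3Rs$ repeats is at most
$$(2n^2\cdot2n^{-7})^{3Rs}\le n^{-12Rs}.$$
There are at most $n^{9Rs}$ sets of size $s$, and $\sum_{s\ge1}n^{-3Rs}<1$. ∎

Fix such maps. Let $Z$ be the set of arrays $z=(z_l(i))_{l\ge0,\,i\in\mathbb Z}$, with $z_l(i)\in A_l$, such that for every $l$:

- $\mathbb Z$ is tiled by intervals of length $n_l$, called *$l$-blocks*, and $z_l$ is constant on each;
- each $(l+1)$-block is a union of $q_l$ $l$-blocks, whose labels spell the word assigned to its own label.

The conditions up to any fixed level define a nonempty closed shift-invariant set. Thus $Z$ is nonempty and compact. Choose an ergodic shift-invariant probability $\zeta$ on $Z$.

The first coordinate of $z_l(i)$ is periodic in $i$ and takes its $q_l$ values equally often. Hence
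$$\zeta(z_l(0)=a)\le1/q_l\qquad(a\in A_l).\tag{2}$$
On an interval of length $n_k$, rows $0,\dots,k$ take at most $n_k|A_k|^2=e^{o(n_k)}$ values. So $(Z,\zeta)$ has entropy zero.

### Different clocks cannot imitate each other

Fix $k\ge1$ and $n=n_k$. For $1\le l\le k$, cut the integer interval $[0,n)$ into consecutive *$l$-intervals* of length $n_l$.

A *scheme* $\sigma$ consists of a set $J\subset[0,n)$ and a chain $b_0(t)\prec\dots\prec b_k(t)$ for each $t\in J$. We require that in each $l$-interval, the pair $(b_{l-1}(t),b_l(t))$ takes each value at most $3n_{l-1}$ times.

The *top labels* of $\sigma$ are the $b_k(t)$. Its *word* is $w(\sigma)=(b_0(t))_{t\in J}$, and its *cost* is
$$c(\sigma)=36R\sum_{l=1}^kn_{l-1}\sum_{l\text{-intervals }I}|b_l(J\cap I)|.$$
Write $\operatorname{lcs}$ for the length of a longest common subsequence.

**Lemma 3.** *If $\sigma$ and $\sigma'$ have no top label in common, then $\operatorname{lcs}(w(\sigma),w(\sigma'))\le c(\sigma)+c(\sigma')$.*

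*Proof.* A common subsequence is an order-preserving matching of times $t\leftrightarrow t'$ with $b_0(t)=b_0'(t')$. Since $b_k(t)\ne b'_k(t')$, each matched pair has a *level* $l\in[1,k]$ such that
$$b_{l-1}(t)=b'_{l-1}(t'),\qquad b_l(t)\ne b'_l(t').$$

Fix $l$. Form a bipartite graph by joining an $l$-interval of $\sigma$ to an $l$-interval of $\sigma'$ when they contain a matched pair. If the edges are listed in the order of the matching, each new edge contains a new vertex. So the graph is a forest. Root its trees, and partition the edges into stars, each joining a vertex to its children. Every vertex lies in at most two stars.

A star with centre $I$ carries at most $n_l$ matched pairs. Let $V$ be the set of $l$-labels occurring on either side of these pairs, so $|V|\le2n_l$. Each matched pair of level $l$ displays a shared pair of $V$ at its endpoint in $I$. By Lemma 2 and the definition of a scheme, the star carries at most $6R|V|\cdot3n_{l-1}$ matched pairs of level $l$.

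The sum of $|V|$ over all stars is at most $2\sum_I|b_l(J\cap I)|+2\sum_I|b'_l(J'\cap I)|$. Summing over $l$ proves the lemma. ∎

## 4. A criterion for $\kappa\le\beta$

Let $T$ be an automorphism of a nonatomic $\sigma$-finite space $(E,m)$. Let $D\subset E$ have measure $\rho\in(0,1]$. Let $a_l:D\to A_l$ be measurable maps with $a_l\prec a_{l+1}$. A particle $e$ *visits* at time $t$ if $T^te\in D$, and it then *displays* the labels $a_l(T^te)$. Assume:

**(H1)** $m\big(\bigcup_{0\le t<n}T^{-t}D\big)\le C_0\rho\,n^\beta$ for all $n\ge1$.

**(H2)** $m(a_l=a)\le\rho/q_l$ for all $l$ and all $a\in A_l$.

**(H3)** For $l\ge1$, in any $n_l$ consecutive times a particle displays at most three $l$-labels, and it displays each value of $(a_{l-1},a_l)$ at most $3n_{l-1}$ times.

Let $\xi$ be a function of $N$ with values in $A_0\cup\{*\}$. Call $\xi$ *correct* if some particle $e\in D$ has $a_0(e)=\xi$.

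**Proposition 4.** *Assume (H1)–(H3), and suppose that*
$$\mathbb P(\xi\text{ is correct})\ge\rho/2,\qquad\mathbb P(\xi\ne*,\ \xi\text{ is not correct})\le\rho/10.\tag{3}$$
*Then every factor of $T_*$ for which $\xi$ is measurable has $\kappa\le\beta$.*

*Proof.* Let $n=n_k$ with $k\to\infty$.

*Step 1: the true scheme.* Call an $l$-interval *crowded* if two different particles display the same $l$-label in it. Counting pairs of Poisson points, and using $q_l\ge n_l^3$, we bound the probability of this by
$$\sum_{a\in A_l}\big(n_l\,m(a_l=a)\big)^2\le n_l^2\rho^2/q_l\le\rho/n_l.$$
Call a time crowded if it lies in a crowded $l$-interval for some $1\le l\le k$. By (1), the expected number of crowded times is at most $\rho n/40$.

Let $J^*$ be the set of uncrowded times $t\in[0,n)$ at which $\xi\circ T_*^t$ is correct. At each such time, choose a particle witnessing correctness and record its chain of labels. By (H3), this gives a scheme $\sigma^*$.

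Let $M_I$ be the number of particles that visit during $I$. By (H3),
$$c(\sigma^*)\le c^*:=108R\sum_{l=1}^kn_{l-1}\sum_{l\text{-intervals }I}M_I.$$
By (H1) and (1), $\mathbb Ec^*\le\rho n/40$. Moreover, $\sigma^*$ has at most $3M_{[0,n)}$ top labels. By Markov's inequality, this is at most $n^\beta\log n$ with probability tending to one.

*Step 2: the tests.* For $\Lambda\subset A_k$ with $|\Lambda|\le n^\beta\log n$, put
$$F_\Lambda(y)=\max_\sigma\big[\operatorname{lcs}(y,w(\sigma))-c(\sigma)\big],$$
where $\sigma$ ranges over schemes with all top labels in $\Lambda$, including the empty scheme. Each $F_\Lambda$ is a test with values in $[0,n]$. Since $|A_k|\le n^{9R}$, there are $\exp O(n^\beta\log^2n)$ of them.

*Step 3: some test is large.* The word $w(\sigma^*)$ is a subsequence of $\xi^n$. Taking for $\Lambda$ the set of top labels of $\sigma^*$, we get
$$\mathbb E\max_\Lambda F_\Lambda(\xi^n)\ge\mathbb E|J^*|-\mathbb Ec^*-o(n)\ge\Big(\frac12-\frac2{40}\Big)\rho n-o(n).$$

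*Step 4: each fixed test is small on average.* Fix $\Lambda$. Delete from $\xi^n$ all symbols $*$; this does not change $F_\Lambda$. Then delete the letters at incorrect times, at crowded times, and at times when some particle displays a $k$-label in $\Lambda$. By (3), Step 1 and (H2), the expected number of these further deletions is at most
$$\rho n/10+\rho n/40+n|\Lambda|\rho/q_k.$$

What remains is the word of a restriction of $\sigma^*$ with no top label in $\Lambda$. By Lemma 3, $F_\Lambda$ is at most $c^*$ on that word. Hence, uniformly in $\Lambda$,
$$\mathbb EF_\Lambda(\xi^n)\le\Big(\frac1{10}+\frac2{40}\Big)\rho n+o(n).$$

Steps 2–4 give $\Delta(\xi^n,n^\gamma)\ge\frac3{10}\rho n-o(n)$ along $n=n_k$, for every $\gamma>\beta$. ∎

## 5. The particle systems and Theorem A

Let $\tau=(\tau_i)_{i\in\mathbb Z}$ be i.i.d. positive integers with
$$\mathbb P(\tau_0>j)=(j+1)^{\beta-1}\qquad(j\ge0).$$
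Then $\mathbb E\tau_0=\infty$. The probabilities $\mathbb P(\tau_0=j)$ decrease in $j$, are less than $1/2$, and are $O(j^{\beta-2})$. So the Shannon entropy $\operatorname{Ent}(\tau_0)$ lies in $[\log2,\infty)$.

Let $T$ be the tower of height $\tau_0$ over the product of the shifts on $z$ and $\tau$. Thus
$$E=\{(z,\tau,v):0\le v<\tau_0\}.$$
The map $T$ increases the integer *age* $v$ by one, except at the top of a column, where it shifts $z$ and $\tau$ and resets $v$ to $0$. Put $D=\{v=0\}$ and $a_l=z_l(0)$. Normalize the tower measure by $m(D)=\log2/\operatorname{Ent}(\tau_0)\le1$.

The induced map on $D$ is the product of an ergodic system and a Bernoulli shift. So $T$ is conservative and ergodic. Also $m(E)=\infty$, and
$$m\Big(\bigcup_{0\le t<n}T^{-t}D\Big)=m(D)\,\mathbb E\min(\tau_0,n)\le m(D)\,n^\beta/\beta.\tag{4}$$

For Theorem B we also give each particle a phase $s$, a speed $x$ and an amplitude $r$:
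$$\widetilde E=E\times[0,1)\times(0,\infty)\times(\mathbb R\setminus\{0\}),\qquad\nu=m\otimes ds\otimes\frac{dx}{x^{1+\alpha H}}\otimes\frac{dr}{|r|^{1+\alpha}},$$
$$\varphi_t(e,s,x,r)=\big(T^{\lfloor s+xt\rfloor}e,\ s+xt\bmod1,\ x,\ r\big).\tag{5}$$
The flow $\varphi$ preserves $\nu$. The sets
$$U_L=\{v<L,\ 1/L\le x\le L,\ |r|\ge1/L\},\qquad L=2,3,\dots,$$
have finite measure and increase to $\widetilde E$.

We prove the next two lemmas for $\varphi_1$. For $T$, use the same proofs with $s=0$, $x=1$ and no amplitude.

**Lemma 5.** *The Poisson suspensions of $T$ and $\varphi_1$ are K.*

*Proof.* Let $\mathcal G$ be generated by $z$, $(\tau_i)_{i<0}$, $v$, $s$, $x$ and $r$. It is $\sigma$-finite, and the $\sigma$-fields $\mathcal G_t=\varphi_t^{-1}\mathcal G$ increase and generate.

Given $\mathcal G$, the next visit of $e$ to $D$ occurs after $i$ steps with probability $\mathbb P(\tau_0=v+i)/\mathbb P(\tau_0>v)$. This decreases in $i$, so it is at most $1/i$. The renewal sequence $(u_i)$ of $\tau_0$ tends to zero, since $\mathbb E\tau_0=\infty$. For $j>M$, the conditional probability that $T^je\in D$ is therefore at most
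$$\sup_{i\ge M}u_i+\frac M{j-M}.$$
Hence this probability tends to zero uniformly as $j\to\infty$.

Let $0\le f\le1_{U_L}$. If $\varphi_t(e,s,x,r)\in U_L$, then $x\ge1/L$ and $e$ visits $D$ at one of the $L$ indices ending at $\lfloor s+xt\rfloor$. So $\mathbb E_\nu[f\circ\varphi_t\mid\mathcal G]\to0$ uniformly as $t\to\infty$. Its integral is constant, so it also tends to zero in $L^2(\nu)$.

Such $f$ span a dense subspace of $L^2(\nu)$. Thus $\mathbb E_\nu[\,\cdot\mid\mathcal G_{-t}]\to0$ strongly, and $\bigcap_t\mathcal G_t$ has no set of finite positive measure. Apply (S2). ∎

**Lemma 6.** *The Poisson suspensions of $T$ and $\varphi_1$ have $\kappa\ge\beta$.*

*Proof.* Fix $0\le\gamma<\beta$ and $0<2\delta<\beta-\gamma$. By density, we may assume that $\xi$ depends only on $N|_{U_L}$.

For a particle $p=(e,s,x,r)$, let $V_n(p)$ count the integers $t\in[0,n)$ with $\varphi_tp\in U_L$. Adding or removing $p$ changes at most $V_n(p)$ letters of $\xi^n$.

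Let $W_n(e)$ count the visits of $e$ to $D$ at indices in $(-L,Ln)$. Each visit accounts for at most $L$ indices of age less than $L$. When $x\ge1/L$, each index is sampled at most $L$ times. Hence $V_n\le L^2W_n$, and (4) gives $\nu(V_n>0)=O(n^\beta)$.

Put $n'=L(n+1)$. If $W_n>j$, then some visit in this range is followed by $j$ gaps of length at most $n'$. Thus
$$m(W_n>j)\le n'\big(1-(n'+1)^{\beta-1}\big)^j,$$
which tends to zero for $j=\lfloor n^{1-\beta+\delta}\rfloor$. So, with probability tending to one, all particles with $V_n>0$ lie in
$$B_n=\{0<V_n\le c_n\},\qquad c_n=L^2n^{1-\beta+\delta}.$$

Let $\lambda=\nu(B_n)=O(n^\beta)$. Write $N|_{B_n}=\sum_{i\le M}\delta_{p_i}$, where the $p_i$ are i.i.d. and $M$ is an independent Poisson variable of mean $\lambda$. Let $Y$ be the word produced by the configuration $\sum_{i\le\lceil\lambda\rceil}\delta_{p_i}$. Then
$$\mathbb E\,d(\xi^n,Y)\le o(n)+2c_n(\sqrt\lambda+1)=o(n).$$
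Changing one $p_i$ moves $Y$ by at most $4c_n$. By (D2),
$$\Delta(Y,n^\gamma)=O\big(n^{1+\delta-(\beta-\gamma)/2}\big)=o(n).$$
Now use (D1). ∎

**Proof of Theorem A.** The suspension $T_*$ is K by Lemma 5. By (S3), its entropy is $m(D)\operatorname{Ent}(\tau_0)=\log2$.

Put $\rho=m(D)$. Then (H1) and (H2) follow from (4) and (2). Successive visits read successive columns of $z$. Any $2n_l$ successive columns meet at most three $l$-blocks, and within one $l$-block each $(l-1)$-label occupies at most $n_{l-1}$ columns. This gives (H3).

Order $A_0$. Let $\xi$ be the least label $a_0$ of a particle in $D$, or $*$ if there is no such particle. Then (3) holds, because $1-e^{-\rho}\ge\rho/2$. Proposition 4 and Lemma 6 give $\kappa(T_*)=\beta$. The remaining assertions follow from Lemma 1. ∎

## 6. Stable processes and Theorem B

### The process

Identify $A_0$ with $\{1,\dots,|A_0|\}$. If $\alpha\ge1$, let $\psi$ be the tent function of height one on $[0,1/8]$. If $\alpha<1$, let $\psi=1_{[0,1/8)}$. Define
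$$g(e,s)=1_D(e)\big(\psi(s)+(1+a_0(e))\,\psi(s-\tfrac14)\big),$$
$$G(e,s,x,r)=r\,g(e,s),\qquad f_t=G\circ\varphi_t-G.$$
Thus each visit emits a pulse made of two bumps, whose heights encode the label.

Let $g_u$ be $g$ composed with the unit-speed flow at time $u$. For $u>0$,
$$\int|g_u-g|^\alpha\,dm\,ds\le C\min(1,u^{\max(1,\alpha)}).\tag{6}$$
Indeed, $g$ is bounded and its support has finite measure. For $\alpha\ge1$ it is Lipschitz along orbits. For $\alpha<1$ the set $\{g_u\ne g\}$ has measure $O(u)$.

Since $0<\alpha H<\max(1,\alpha)$, the bound (6) is integrable against $u^{-1-\alpha H}du$. Hence $\int\min(1,f_t^2)\,d\nu<\infty$. As $f_t$ is odd in $r$, the limit
$$X_t=\lim_{j\to\infty}\ \sum_{p\in N:\ |f_t(p)|>1/j}f_t(p)\tag{7}$$
exists almost surely. Integrating out $r$ gives
$$\mathbb E\,e^{i\sum_j\lambda_jX_{t_j}}=\exp\Big(-c_\alpha\int\Big|\sum_j\lambda_j(g_{xt_j}-g)\Big|^\alpha dm\,ds\,\frac{dx}{x^{1+\alpha H}}\Big).$$
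So $X$ is a nonzero S$\alpha$S process. The substitution $x\mapsto x/c$ shows that it is $H$-self-similar. Also $X_u\circ(\varphi_t)_*=X_{t+u}-X_t$. Therefore $X$ has stationary increments, and its increment flow is a factor of the Poisson suspension of $\varphi$.

By Lemmas 5, 6 and 1, $X$ is K and $\kappa(\theta_1)\ge\beta$. For $u,v\le t$, the function $f_u-f_v$ is $\mathcal G_t$-measurable. So the remote past of the increments is trivial, by (S2). This proves part 1.

### Reading the labels from $X$

To prove $\kappa(\theta_1)\le\beta$ we need a function of $X$ that satisfies (3). We use the fact that a very large increment is usually caused by a single particle.

For $u\ge1$ let
$$D_u=D\times[0,1)\times[1,2]\times(u,\infty),\qquad\rho_u=\nu(D_u)=u^{-\alpha}\rho_1.$$
Give $D_u$ the labels $a_l(e)$, and put $D_u^a=D_u\cap\{a_0=a\}$.

At a speed in $[1,2]$, any $n$ consecutive integer times sample distinct indices within $2n$ consecutive steps of $T$. Hence (4), (2) and the block count in the proof of Theorem A show that $(\varphi_1,D_u)$ satisfies (H1)–(H3) with $\rho=\rho_u$.

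*Step 1: each $D_1^a$ belongs to $\sigma(f_t:t\in\mathbb Q)$.* The path $t\mapsto f_t(p)$ is right-continuous, so its values at rational times determine it. It equals $-G(p)$ on a set of lower density at least $3/4$, so it determines $t\mapsto G(\varphi_tp)$.

The widths of the bumps give $x$, and the lowest bumps give $r$. The bumps of height $r$ mark the starts of the pulses, and the bump following each gives the label. Finally, $e\in D$ exactly when a pulse starts in $(-1/x,0]$.

Thus $D_1^a$ is a Borel set that is a union of fibres of the Borel map $p\mapsto(f_t(p))_{t\in\mathbb Q}$. The claim follows from Lusin's separation theorem.

*Step 2: reduction to finitely many times.* Consider the sets $\{(f_{t_1},\dots,f_{t_d})\in B\}$, with rational $t_i$ and with $B$ Borel and bounded away from $0$. They form a ring of sets of finite measure. The ring generates $\sigma(f_t:t\in\mathbb Q)$, and countably many of its members cover $\widetilde E$. So each $D_1^a$ can be approximated in measure by such sets.

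Use the same times for all $a$, and write $\mathbf f=(f_{t_1},\dots,f_{t_d})$. Make the sets $B$ disjoint, approximate them from inside by compact sets, and take small neighbourhoods. We obtain bounded open sets $O_a\subset\mathbb R^d$ whose closures are disjoint and avoid $0$, with
$$\sum_a\nu\big(D_1^a\cap\{\mathbf f\in O_a\}\big)\ge0.99\,\rho_1,\qquad\sum_a\nu(\mathbf f\in\overline{O_a})\le1.01\,\rho_1.\tag{8}$$

*Step 3: the observable.* Let $\mathbf X=(X_{t_1},\dots,X_{t_d})$. Define $\xi_u=a$ if $\mathbf X/u\in O_a$, and $\xi_u=*$ if there is no such $a$.

The vector $\mathbf X/u$ has the law at time $u^{-\alpha}$ of the symmetric Lévy process with Lévy measure $\nu\circ\mathbf f^{-1}$. The small-time limit for Lévy processes [Sat, Cor. 8.9] gives $\limsup u^\alpha\,\mathbb P(\mathbf X/u\in C)\le\nu(\mathbf f\in C)$ for compact $C\not\ni0$. By (8),
$$\limsup_{u\to\infty}u^\alpha\,\mathbb P(\xi_u\ne*)\le1.01\,\rho_1.$$

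Let $M_u$ count the particles in $D_u$ whose label $a_0$ equals $\xi_u$. Adding a particle $p$ adds $\mathbf f(p)$ to $\mathbf X$. Mecke's formula and the substitution $r\mapsto ur$ give
$$u^\alpha\,\mathbb EM_u=\sum_a\int_{D_1^a}\mathbb P\big(\mathbf f(p)+\mathbf X/u\in O_a\big)\,\nu(dp).$$
The sets $O_a$ are open, so Fatou's lemma and (8) give $\liminf u^\alpha\,\mathbb EM_u\ge0.99\,\rho_1$. Moreover,
$$\mathbb P(M_u\ge1)\ge\mathbb EM_u-\mathbb E\big[N(D_u)(N(D_u)-1)\big]=\mathbb EM_u-\rho_u^2.$$

For large $u$ we therefore have $\rho_u\le1$ and
$$\mathbb P(\xi_u\text{ is correct})\ge0.98\,\rho_u,\qquad\mathbb P(\xi_u\ne*)\le1.02\,\rho_u.$$
This implies (3). Since $\xi_u$ is a function of $X$, Proposition 4 gives $\kappa(\theta_1)\le\beta$. With Lemma 1, this proves part 2.

For part 3, let $S$ be the shift of the sequence $(X_{j+1}-X_j)$. It is a factor of $\theta_1$, so it is K. By self-similarity, $S^q$ is isomorphic to the factor of $\theta_1$ generated by $(X_{j/q})_{j\in\mathbb Z}$. So $\kappa(S^q)\ge\beta$ for all $q\ge1$. By Proposition 4, equality holds when $q$ is a common denominator of $t_1,\dots,t_d$.

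Thus the isomorphism invariant $\inf_q\kappa(S^q)$ equals $\beta$, whereas it equals $1$ for a Bernoulli shift. This proves Theorem B. ∎

## 7. Proof of Theorem C

### The implications

A mixed moving average is an equivariant function of the i.i.d. restrictions of $M$ to the sets $W\times[j,j+1)$. It is therefore Bernoulli by (S1). Bernoulli implies K, and both K and mixing imply ergodicity.

Suppose $X$ is ergodic. We use a spectral argument for self-similar flows due to Katok and Thouvenot [KT]. Let $\mu$ be the maximal spectral type of $\theta$ on functions of mean zero. Ergodicity gives $\mu(\{0\})=0$. Scaling conjugates $(\theta_t)$ to $(\theta_{ct})$, so $\mu$ is equivalent to all its dilates.

If $A\subset\mathbb R\setminus\{0\}$ is Lebesgue null, then $\int_0^\infty\mu(cA)\,dc/c=0$ by Fubini's theorem. Hence $\mu(A)=0$. So $\mu$ is absolutely continuous, and the flow is mixing.

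Multiple mixing follows as in [Mar]. Let $Y_1,\dots,Y_d$ be linear combinations of increments, and let the gaps between $t_1,\dots,t_d$ tend to infinity. Every limit law of the tight family $(Y_j\circ\theta_{t_j})_{j\le d}$ is S$\alpha$S with pairwise independent coordinates. Its coordinates are therefore independent [ST, §3.5]. The exponentials $e^{iY}$ span a dense subspace of $L^2$, so the flow is mixing of all orders.

Theorem B shows that K does not imply Bernoulli. Two counterexamples remain.

### Ergodic but not K

Let $T$ be the tower over $y\mapsto y+1$ on the 2-adic integers, with Haar measure and with $\mathbb Z$ removed. Take the height to be $4^{\operatorname{val}(y)}$, where $\operatorname{val}$ is the 2-adic valuation. Let $D$ be the base and $a_0\equiv1$. Formulas (5)–(7) again give a nonzero S$\alpha$S $H$-sssi process $X$.

For each $(x,r)$, the flow is ergodic and has infinite measure. So $\varphi$ has no nonzero integrable invariant function. If $\varphi_1$ had an invariant set $A$ of finite positive measure, $\int_0^11_A\circ\varphi_t\,dt$ would be such a function. By (S2), $X$ is ergodic. We show that it has entropy zero.

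Call $(1_D(T^je))_{j\in\mathbb Z}$ the *pattern* of $e$. Given $n$, choose $i$ with $n\le4^i<4n$. Gaps of length at least $4^i$ cut the pattern into identical clusters of length at most $4^i$. A window of length $n$ meets at most one cluster. So patterns have $O(n)$ subwords of length $n$. Also
$$m\Big(\bigcup_{0\le t<n}T^{-t}D\Big)=\sum_{j\ge0}2^{-j-1}\min(4^j,n)=O(\sqrt n).$$

Consider the particles whose pattern is nonzero on $[-L,L]$ and for which $x,|r|\in[2^{-L},2^L]$. Divide them into finitely many cells according to the pattern on $[-L,L]$ and the values $\lfloor2^Ls\rfloor$, $\lfloor2^Lx\rfloor$, $\lfloor2^Lr\rfloor$. Let $\xi_L$ be the vector of Poisson counts of the cells. These vectors have finite entropy. They generate increasing $\sigma$-fields, and $X$ is measurable with respect to their limit.

The itinerary of one particle through the cells at times $0,\dots,n-1$ is determined by three things:

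- its cells in $x$ and $r$;
- a subword of its pattern of length $O(n)$;
- the sequence $(\lfloor2^L(s+xt)\rfloor)_{0\le t<n}$.

The last sequence is constant on each face of an arrangement of $O(n^2)$ lines in the $(s,x)$-rectangle. So there are $O(n^5)$ itineraries.

The number $M$ of particles that enter a cell before time $n$ has mean $O(\sqrt n)$. Therefore
$$\operatorname{Ent}(\xi_L^n)\le\operatorname{Ent}(M)+O(\log n)\,\mathbb EM=O(\sqrt n\log n).$$
Hence $X$ has entropy zero, and it is not K.

### Bernoulli but not a mixed moving average

Let $m$ be the $\sigma$-finite law of two-sided Brownian motion $B$, with $B_0$ distributed according to Lebesgue measure. It is shift invariant. The excursion intervals $(a,a+\ell)$ of $B$ away from zero have intensity $c\,\ell^{-3/2}da\,d\ell$. Put
$$g_t(B)=\sum_{(a,a+\ell)}\ell^{H-1/(2\alpha)}\,\psi\Big(\frac{t-a}\ell\Big).$$
At most two excursions contribute to $g_1-g_0$. As in (6),
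$$\int|g_1-g_0|^\alpha dm\le C\int_0^\infty\ell^{\alpha H-1}\min(1,\ell^{-\max(1,\alpha)})\,d\ell<\infty.$$

Define $X$ by (7), with $f_t(B,r)=r(g_t(B)-g_0(B))$ and intensity $m\otimes|r|^{-1-\alpha}dr$. The map $B\mapsto c^{-1/2}B_{c\,\cdot}$ sends $m$ to $c^{1/2}m$. It follows that $X$ is a nonzero S$\alpha$S $H$-sssi process.

The unit shift is conservative, because the Gaussian random walk is recurrent. So $\sum_j|g_{j+1}-g_j|^\alpha=\infty$ almost everywhere on $\{g_1\ne g_0\}$. For the unit increments of a mixed moving average, the corresponding sum is finite almost everywhere. That property does not depend on the spectral representation [Ros, §4]. Hence $X$ is not a mixed moving average.

Finally, we show that the suspension is Bernoulli. This is a Brownian version of [Kal1, Gra]. Consider finite-valued functions $\xi$ of the particles with $|B_0|\le L$ and $|r|\ge1/L$. Let $\xi$ depend only on their paths on $[-L,L]$ and on their *colours*, meaning the cells of $r$ in some finite partition. Such functions are dense.

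Take two independent coloured configurations at time zero. For each colour, number the particles by $i\in\mathbb Z\setminus\{0\}$ in order from the origin, and pair particles with the same number. The expected initial distance within pair $i$ is $O(\sqrt{|i|})$. Run the two paths independently until they meet, and together afterwards.

Pair $i$ has not met by time $t/2$ with probability $O(\sqrt{|i|/t})$. Given the paths up to that time, each member lies in $[-L,L]$ at time $t$ with probability $O(t^{-1/2})$. Summed over $|i|\le t^{3/5}$, the product of these bounds is $O(t^{-1/10})$. The expected number of the remaining particles in $[-L,L]$ at time $t$ is at most
$$C\sum_{|i|>t^{3/5}}\big(e^{-c|i|}+e^{-ci^2/t}\big)\to0.$$
So the two values of $\xi$ at time $t$ agree with probability tending to one.

Conditionally on the entire past of the first system, the second has its unconditional law. Thus the conditional and unconditional laws of the next $n$ values of $\xi$ can be coupled with $o(n)$ expected disagreements. The overlap of the observation windows with the past affects only $O(L)$ values. This is the very weak Bernoulli property. By (S1), the suspension and its factor $X$ are Bernoulli. ∎
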